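\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theor}{Theorem}[section]
\newtheorem{Prop}[Theor]{Proposition}
\newtheorem{Lemma}[Theor]{Lemma}
\newtheorem{Cor}[Theor]{Corollary}
\newtheorem{Q}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Schreier graphs and ends of exceptional leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duminy proved that the semiproper leaves in an exceptional minimal set of a $C^2$ foliation of codimension one have a Cantor set of ends. These leaves form a meagre set, and the same conclusion has been conjectured for the generic leaf. In this paper we show that every leaf in such a minimal set is quasi-isometric to the $3$-regular tree, and so has a Cantor set of ends. We also prove Dippolito's conjecture that the holonomy of a semiproper leaf, restricted to the minimal set, is infinite cyclic. It follows that only three surfaces can be exceptional leaves of an oriented foliation of a closed oriented $3$-manifold. We assume neither analyticity nor the existence of a Markov partition.
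\end{abstract}
\maketitle

\section{Introduction}

A \emph{minimal set} of a foliation $\mc F$ of a closed manifold $M$ is a non-empty closed union of leaves in which every leaf is dense. In codimension one, a minimal set $X$ which is neither a compact leaf nor all of $M$ is transversely a Cantor set, and is called \emph{exceptional}. The countably many leaves of $X$ which border on $M\setminus X$ are called \emph{semiproper}.

By theorems of Ghys \cite{Gh95} and of Cantwell and Conlon \cite{CC98}, a typical non-compact leaf of a minimal set has $1$, $2$ or a Cantor set of ends. Here `typical' refers to a harmonic measure in the first theorem and to Baire category in the second. The other leaves can be quite different. Clark, Fokkink and Lukina \cite{CFL} constructed solenoids in which leaves with $1$, $2$ and $2n$ ends coexist, and asked whether the two meanings of `typical' give the same answer in solenoids. It is now known that all orientable open surfaces occur in one solenoid \cite{ABMP}, and that each of them is a leaf of a minimal foliation of a closed $3$-manifold \cite{GM}.

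Exceptional minimal sets of class $C^2$ have long been expected to be rigid. Duminy showed that their semiproper leaves have a Cantor set of ends, see \cite{CC02}. As the examples of \cite{CFL} illustrate, a meagre set of leaves with many ends is compatible with a generic leaf with one end. The conjecture that the generic leaf has a Cantor set of ends is recorded in \cite[Chapter 11]{AC}. We prove it for all leaves, and determine their large scale geometry.

\begin{Theor}\label{thm:tree}
Let $X$ be an exceptional minimal set of a transversely orientable $C^2$ foliation of codimension one of a closed manifold. Then every leaf in $X$ is quasi-isometric to the $3$-regular tree. In particular, every leaf in $X$ has a Cantor set of ends.
\end{Theor}

Passing to a double cover, one sees that the statement about ends does not need transverse orientability. The theorem is false in class $C^{1+\alpha}$, $\alpha<1$, as suspensions of Denjoy's examples show.

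The \emph{holonomy group relative to $X$} of a leaf is obtained by restricting its holonomy germs to the trace of $X$ on a transversal. The first assertion below was conjectured by Dippolito \cite[pp.~448--449]{Di}; see \cite[Section 2]{AFK} for the role of this problem.

\begin{Theor}\label{thm:hol}
Let $X$ be as in Theorem \ref{thm:tree}. The holonomy group relative to $X$ of each semiproper leaf is infinite cyclic, and is generated by a contraction. For an arbitrary leaf in $X$ this group is free abelian of rank at most $2$, and it is trivial for all but countably many leaves.
\end{Theor}

\begin{Cor}\label{cor:surf}
Suppose in addition that $M$ is an orientable $3$-manifold. Then one of the following holds.
\begin{enumerate}
\item Every leaf in $X$ is the orientable surface with a Cantor set of ends, all accumulated by genus.
\item Every leaf in $X$ is a sphere minus a Cantor set, except for at most countably many, each of which is a torus minus a Cantor set.
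\end{enumerate}
\end{Cor}

The closest earlier results need extra structure. For minimal sets generated by a Markov pseudogroup, the ends and the holonomy of leaves were determined by Cantwell and Conlon \cite{CC88,CC89}. For finitely generated groups of real-analytic circle diffeomorphisms with a minimal Cantor set, point stabilisers are cyclic by a lemma of Hector, the group is virtually free by a theorem of Ghys \cite{Gh87}, and the dynamics was described by Deroin, Kleptsyn and Navas \cite{DKN}. Extending that theory from groups to foliations is listed as open, even in the analytic case, in \cite[Section 8.1]{NY}.

As in \cite{CFL}, we replace leaves by Schreier graphs. The analytic part of the proof shows that every interval meeting the transverse Cantor set meets a gap which is long compared with its distance to the ends of the interval. The geometric part uses these gaps to cut all Schreier graphs along sets of bounded diameter. Duminy's theorem is not used.

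Several tools are borrowed. These are the distortion estimate of Schwartz and Sacksteder \cite{Sa}, the principle that $C^2$ maps almost preserve cross-ratios \cite{MS}, and the almost orthogonality of molecules \cite{FJ}. Our cones are analogous to the cones in free groups used in \cite{DKN}. The division of points into conical and non-conical ones is modelled on Kleinian groups \cite{BM}.

Section \ref{sec:prelim} fixes notation and recalls facts about trees. Section \ref{sec:gaps} contains the estimate on gaps. The theorems are proved in Section \ref{sec:graphs}, and Section \ref{sec:concl} poses two questions.

\section{Preliminaries: Schreier graphs of leaves and trees}\label{sec:prelim}

\subsection{The holonomy pseudogroup}

Choose finitely many transverse arcs which meet $X$ and have endpoints outside $X$, and place them disjointly in $\R$. The trace of $X$ is a Cantor set $C$. By compactness, the holonomy germs at points of $C$ are generated by a finite symmetric set $S$ of increasing $C^2$ diffeomorphisms $s:U_s\to U_{s^{-1}}$ between bounded open intervals, see \cite{CaC}. We arrange that each $s$ extends to a $C^2$ diffeomorphism of the closures and, since $C$ is nowhere dense, that $\partial U_s\cap C=\emptyset$. We have $s(C\cap U_s)=C\cap U_{s^{-1}}$.

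A \emph{word} is a composition of generators, on its natural domain, which is an interval. Every orbit in $C$ is dense in $C$. By Sacksteder's theorem \cite{Sa}, some word fixes a point of $C$ with derivative less than $1$.

Fix $\beta\ge2$ with $s'\le\beta$ for all $s\in S$, and fix $\rho_0>0$ smaller than all the distances $\dist(\partial U_s,C)$. An interval of length at most $\rho_0$ which meets $C$ is either contained in $U_s$ or disjoint from it. Lebesgue measure is denoted by $|\cdot|$.

A \emph{gap} is a component of $\R\setminus C$. We join gaps $G$ and $G'$ by an edge labelled $s$ if $s(G\cap U_s)=G'\cap U_{s^{-1}}\ne\emptyset$. If $|G|\le\rho_0$, this simply means that $s(G)=G'$. For a bounded gap $G$ we write $KG$ for its open neighbourhood of radius $K|G|$.

\subsection{Schreier graphs and germ graphs}

The \emph{Schreier graph} $\Lambda(x)$ of $x\in C$ has the orbit of $x$ as its vertex set, and an edge labelled $s$ from $y$ to $s(y)$ whenever $y\in U_s$. It is quasi-isometric to the leaf through $x$, and so has the same space of ends \cite{AC}.

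Suppose that $C$ accumulates on $x$ from the right. The \emph{right germ} of a word $g$ at $x$ is the germ of its restriction to $C\cap[x,\infty)$. Right germs are the vertices of the \emph{germ graph} $\Lambda^+(x)$, with edges from $g$ to $sg$. A vertex $v$ represented by $g$ has a \emph{position} $\bar v=g(x)$ and a \emph{height} $\hgt(v)=g'(x)$. Along an edge the height changes by a factor of at most $\beta$.

The right germs fixing $x$ form a group $\mc H^+(x)$. It acts freely on $\Lambda^+(x)$, with quotient $\Lambda(x)$. Left germs give $\Lambda^-(x)$ and $\mc H^-(x)$, and at least one side is available at every $x$. If all words fixing $x$ have derivative $1$ at $x$, then heights are also defined on $\Lambda(x)$.

\subsection{Graphs quasi-isometric to trees}

A connected graph has the \emph{bottleneck property} if, for some integer $\Delta$, each vertex of each geodesic lies within distance $\Delta$ of every path with the same endpoints. This criterion for being quasi-isometric to a tree is due to Manning \cite{Ma}. We use it in the following form.

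\begin{Lemma}\label{lem:bottle}
Let a graph of bounded valence have the bottleneck property.
\begin{enumerate}
\item Let $Y$ be a connected subgraph, and $E$ a component of the set of vertices at distance more than $2\Delta$ from $Y$. Then the frontier of $E$, that is, its set of vertices at distance $2\Delta+1$ from $Y$, has diameter at most $6\Delta+4$.
\item The graph is quasi-isometric to a tree of bounded valence.
\end{enumerate}
\end{Lemma}

\begin{proof}
Frontier vertices $a,b$ can be joined through $E$, and also through $Y$. So a vertex of a geodesic $[a,b]$ at distance more than $3\Delta+1$ from $a$ and $b$ would be within $\Delta$ of both $E$ and $Y$. This is impossible, which proves (1). Now let $Y$ range over the balls about a base vertex. Collapse each of the resulting frontiers, and the ball of radius $2\Delta$, to a point. After deleting loops and repeated edges we obtain the required tree.
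\end{proof}

A tree is \emph{bushy} if every vertex is within a uniformly bounded distance of a vertex with at least three unbounded complementary components. Every bushy tree of bounded valence is quasi-isometric to the $3$-regular tree $T_3$ \cite{MSW}.

\section{Gaps of an exceptional minimal set}\label{sec:gaps}

Given a finite set of gaps, call a gap \emph{marked} if it is joined to one of them by a path. In this section we prove the following statement.

\begin{Prop}\label{prop:gap}
The finite set of gaps and a constant $K_0\ge1$ can be chosen so that every bounded open interval $J$ which meets $C$ also meets a marked gap $G$ with
\[
\dist(G\cap J,\partial J)\le K_0\,|G\cap J|.
\]
\end{Prop}

Throughout the section, constants implied by $\lesssim$ and $O(\cdot)$ depend only on $C$ and $S$.

\subsection{A projective density}

For $J=(x,y)$ put
\[
W_J(t)=\Big(\frac{t-x}{y-t}\Big)^{7},\qquad w_J=W_J',\qquad
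\kappa_J=\frac{w_J'}{w_J}=\frac6{t-x}+\frac8{y-t}.
\]
The weight $w_J$ is increasing. Given $u\in J$, write $r=\dist(u,\partial J)$ and $\langle t\rangle=1+|t-u|/r$. Then
\begin{equation}\label{eq:kernel}
\frac{w_J(t)}{W_J(u)}\lesssim \frac1r\langle t\rangle^{-8}\qquad(x<t\le u).
\end{equation}
Indeed, $w_J(u)/W_J(u)\le14/r$. If $r=u-x$ then $\langle t\rangle\le2$, and if $r=y-u$ then $w_J(t)/w_J(u)\le\langle t\rangle^{-8}$.

A family $\mc B$ of measurable subsets of $\R$ is \emph{invariant} if for all $B\in\mc B$ and $s\in S$ there is $B'\in\mc B$ with $s(B\cap U_s)=B'\cap U_{s^{-1}}$. For such a family define
\[
\eta(J)=\sup_{B\in\mc B}\ \sup_{u\in J}\ \frac1{W_J(u)}\int_x^u\one_B\,w_J\ \in[0,1].
\]

Suppose that $E=(x_E,y_E)$ satisfies $\eta(E)\le c$. For $B\in\mc B$ put
\[
P_E(t)=\frac1{w_E(t)}\int_{x_E}^t(c-\one_B)\,w_E .
\]
Since $W_E/w_E\le\dist(\cdot,\partial E)$, this Lipschitz function satisfies
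\begin{equation}\label{eq:P}
0\le P_E\le c\,\dist(\cdot,\partial E),\qquad P_E'+\kappa_EP_E=c-\one_B.
\end{equation}
Integrating over $E$ with $c=\eta(E)$, we get
\begin{equation}\label{eq:mean}
|B\cap E|\le\eta(E)\,|E|.
\end{equation}
If $E\subset J$, then $\kappa_E\ge\kappa_J$ on $E$, and for $t\in E$ we have
\begin{equation}\label{eq:enlarge}
\int_{x_E}^t(c-\one_B)\,w_J=P_E(t)w_J(t)+\int_{x_E}^t(\kappa_E-\kappa_J)P_E\,w_J\ \ge0.
\end{equation}

The next proposition says that a bound on $\eta$ can be carried along an orbit, with a loss which does not depend on the distance travelled.

\begin{Prop}\label{prop:carry}
For every $\theta>0$ there is $\rho>0$ with the following property. Let $\mc B$ be an invariant family, let $z,z'\in C$ lie in one orbit, and let $J_0\ni z$ satisfy $\eta(J_0)\le c_0$, where $0<c_0\le1$. Then there is an interval $J'$, which either contains $z'$ or has length at least $\rho$, with $\eta(J')\le c_0+\theta$. If $\mc B$ consists of a single set, then moreover $\eta(J')\le(1+\theta)c_0$.
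\end{Prop}

The proof occupies the next two subsections. Take $\rho<\rho_0$ small, and a path $z=z_0,z_1,\dots$ ending at $z'$, with $z_j=s_j(z_{j-1})$. We may assume that $|J_0|<\rho$. Put $\Omega_0=J_0$. As long as $|J_{j-1}|<\rho$ and the path has not ended, define
\[
I_j=s_j(J_{j-1}),\qquad\Omega_j=\Omega_{j-1}\cup I_j,\qquad c_j=\max\{c_{j-1},\eta(J_j)\},
\]
where $J_j\ni z_j$ is the component of $\Omega_j$ containing $I_j$. Let $n$ be the last index, and $J'=J_n$. All the $J_j$ have length at most $(\beta+2)\rho$. Each component of $\Omega_j$ is one of $J_0,\dots,J_j$, and so has $\eta\le c_j$.

We must estimate $c_n-c_0$. Call $j$ \emph{critical} if $c_j>c_{j-1}$.

\subsection{A single critical step}

Fix a critical $j$. Write $c=c_{j-1}$, $\Omega=\Omega_{j-1}$, $I=I_j=(x_I,y_I)$ and $J=J_j=(x,y)$, and put $W=W_J$, $w=w_J$. Choose $B\in\mc B$ and $u\in J$ so that the function $F(t)=\int_x^t(c-\one_B)w$ satisfies
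\begin{equation}\label{eq:crit}
F(u)/W(u)\le-\tfrac12(c_j-c)<0.
\end{equation}
We may assume that $u\notin\Omega$, so that $u\in I$. Indeed, if $u$ lies in a component $E$ of $\Omega$, then $F(x_E)\le F(u)<0$ by \eqref{eq:enlarge}. So $x_E\in J$, and $x_E$ also satisfies \eqref{eq:crit}.

Let $L$ be a shortest component of $J\setminus\{u\}$, so that $|L|=r$. Put
\[
m=|B\cap J\setminus\Omega|,\qquad\mu=m+cr^2,\qquad a=(c\mu/r)^{1/2}.
\]
For $R\ge r$, say that a function $f$ on $\R$ is \emph{adapted to $R$} if, for all $t$ and $\sigma$,
\[
|f(t)|\lesssim\frac{ar}R\Big(1+\frac{|t-u|}R\Big)^{-3},\qquad
\|f(\cdot+\sigma)-f\|_1\lesssim ar\Big(\frac{|\sigma|}R\Big)^{1/3}.
\]

Let $g=s_j^{-1}$ and $N=g''/g'$. Form $P_{J_{j-1}}$ with a member of $\mc B$ whose trace on $J_{j-1}$ is $g(B\cap I)$, and put $Q=(P_{J_{j-1}}\circ g)/g'$. By \eqref{eq:P}, on $I$ we have
\[
0\le Q\lesssim c\,\dist(\cdot,\partial I),\qquad Q'+(\kappa_I+e)Q=c-\one_B,
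\]
where $e=(\kappa_{J_{j-1}}\circ g)g'+N-\kappa_I$.

Let $T_{p,t}(v)=2|v-p|/(t-p)^2$ for $v$ between $p$ and $t$, and $T_{p,t}=0$ elsewhere. This is a probability density. For $p\in\partial I$ and $t\in I$,
\[
\frac{g'(t)}{g(t)-g(p)}-\frac1{t-p}
=\frac{\int_p^t(v-p)g''(v)\,dv}{(t-p)(g(t)-g(p))}
=\frac12\int NT_{p,t}+O(|I|).
\]
Therefore
\begin{equation}\label{eq:e}
e(t)=N(t)+3\int NT_{x_I,t}-4\int NT_{y_I,t}+O(|I|).
\end{equation}
In particular $|e|\lesssim1$.

Define $h=Qw/W(u)$ on $(x_I,u]$, and $h=0$ elsewhere. On $(x_I,u)$ we have
\begin{equation}\label{eq:hode}
h'=(c-\one_B)\,w/W(u)-(\kappa_I-\kappa_J+e)h.
\end{equation}
Either $x_I=x$, or $(x,x_I]$ lies in a component of $\Omega$ with left endpoint $x$. So $F(x_I)\ge0$ by \eqref{eq:enlarge}, and integration gives
\begin{equation}\label{eq:hint}
h(t)+\int_{x_I}^t(\kappa_I-\kappa_J+e)h\le F(t)/W(u)\qquad(x_I<t\le u).
\end{equation}
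Take $t=u$. From \eqref{eq:crit} and $\kappa_I\ge\kappa_J$ we obtain
\begin{equation}\label{eq:cost}
c_j-c_{j-1}\le-2\int eh.
\end{equation}
We also see that $\kappa_I-\kappa_J<|e|$ somewhere. As $\kappa_I-\kappa_J\ge|J\setminus I|/|J|^2$, for small $\rho$ this implies
\begin{equation}\label{eq:IJ}
|J\setminus I|\le|J|/4.
\end{equation}

The following lemma bounds $h$ in terms of $m$, which counts only the part of $B$ not seen at earlier steps.

\begin{Lemma}\label{lem:h}
The function $h$ is adapted to $r$, and $\int h\lesssim cr$.
\end{Lemma}

\begin{proof}
We have $Q\lesssim c$ and $Q(t)\lesssim cr\langle t\rangle$. So \eqref{eq:kernel} and \eqref{eq:hode} give the upper bounds
\begin{equation}\label{eq:crude}
h(t)\lesssim c\langle t\rangle^{-7},\qquad h'(t)\lesssim\frac cr\langle t\rangle^{-8}\qquad(t<u).
\end{equation}
Hence $\int h\lesssim cr$. The only jump of $h$ is downwards, at $u$, so its total variation is $O(c)$.

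Let $P=P_E$ on each component $E\subset J$ of $\Omega$, and $P=0$ elsewhere. Let $A=(\kappa_E-\kappa_J)P_Ew$ on each such $E$, and $A=cw$ elsewhere. By \eqref{eq:enlarge},
\[
F(t)=P(t)w(t)+\int_x^tA-\int_{B\cap(x,t)\setminus\Omega}w .
\]
Since $F(u)<0$, we get $\int_x^uA\le m\,w(u)$. As $A\ge0$, it follows that $F\le Pw+m\,w(u)$ on $(x,u)$. For $E$ to the left of $u$ and $t\in E$,
\[
\kappa_E(t)-\kappa_J(t)\ge\frac1{u-t}-\frac1{y-t}\ge\frac1r\langle t\rangle^{-2}.
\]
Thus $\int_x^uPw\,\langle t\rangle^{-2}dt\le rm\,w(u)$. By \eqref{eq:hint} we have $h\le F/W(u)+O(cr)$ on $(x_I,u]$. Together with $rw(u)\le14W(u)$, these estimates give
\begin{equation}\label{eq:mass}
\int h(t)\langle t\rangle^{-2}dt\lesssim\mu.
\end{equation}

Fix $t<u$. By the second bound in \eqref{eq:crude}, $h\ge h(t)/2$ on $[t-\ell,t]$, where $\ell$ is a small constant multiple of $h(t)r\langle t\rangle^8/c$. By the first bound, $\ell\lesssim r\langle t\rangle$. So \eqref{eq:mass} gives $h(t)\ell\langle t\rangle^{-2}\lesssim\mu$, that is, $h(t)\lesssim a\langle t\rangle^{-3}$.

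Splitting the integral at $\langle t\rangle=\lambda$, we get $\int h\lesssim\lambda^2\mu+cr\lambda^{-6}$ for every $\lambda>0$. Hence $\int h\lesssim\mu^{3/4}(cr)^{1/4}$. The bound on the variation gives $\|h(\cdot+\sigma)-h\|_1\lesssim c|\sigma|$. Taking a geometric mean,
\[
\|h(\cdot+\sigma)-h\|_1\lesssim(c|\sigma|)^{1/3}\big(\mu^{3/4}(cr)^{1/4}\big)^{2/3}=ar(|\sigma|/r)^{1/3}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:hp}
For $p\in\partial I$, the function $h^p=\int h(t)T_{p,t}\,dt$ is adapted to $R=r+|u-p|$.
\end{Lemma}

\begin{proof}
We have $\int T_{p,t}(v)\,dt=2$ for $v\ne p$. If $|v-p|\ge2R$, only points with $|t-u|\ge|v-p|/2$ contribute to $h^p(v)$. So $h^p(v)\lesssim a(r/|v-p|)^3$, which suffices for these $v$.

Now split $h$ according to whether $|t-p|\ge R/4$ or not. The first part has integral $O(ar)$, and there $T_{p,t}\le8/R$. The second part is bounded by $O(a(r/R)^3)$. Hence $h^p\lesssim ar/R$ everywhere. Finally,
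\[
\|T_{p,t}(\cdot+\sigma)-T_{p,t}\|_1\lesssim(|\sigma|/|t-p|)^{1/3},
\]
and the same splitting gives $\int h(t)|t-p|^{-1/3}dt\lesssim arR^{-1/3}$.
\end{proof}

Put $\gamma=h+3h^{x_I}-4h^{y_I}$. This function vanishes outside $\bar I$ and has integral zero. By \eqref{eq:e}, \eqref{eq:cost} and Lemma \ref{lem:h},
\begin{equation}\label{eq:cost2}
c_j-c_{j-1}\le-2\int N\gamma+O(cr|J|).
\end{equation}
For the endpoint $p$ of $I$ on the side of $L$ we have $|u-p|\le r$. For the other one, $|J|/4\le|u-p|\le|J|$ by \eqref{eq:IJ}. So $\gamma$ is the sum of a function adapted to $r$ and a function adapted to $|J|$. Subtracting multiples of $\one_L$ and $\one_J$ from them, we obtain
\begin{equation}\label{eq:split}
\gamma=f^{(1)}+f^{(2)}+b\Big(\frac{\one_L}r-\frac{\one_J}{|J|}\Big),\qquad|b|\lesssim ar,
\end{equation}
where $f^{(1)}$ and $f^{(2)}$ have integral zero and are adapted to $r$ and $|J|$ respectively.

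\subsection{Summing over the critical steps}

We now attach the index $j$ to the objects just constructed. Let $i<j$ be critical. Since $u_j\notin\Omega_{j-1}$, the interval $J_i$ is either disjoint from $J_j$ or contained in $J_j\setminus\{u_j\}$. In particular,
\begin{equation}\label{eq:double}
L_i\cap L_j\ne\emptyset\quad\Longrightarrow\quad 2r_i\le|J_i|\le r_j\le|J_j|/2.
\end{equation}
Summing a geometric series at each point, we get
\begin{equation}\label{eq:geom}
\sum_jr_j|J_j|=\int\sum_j|J_j|\one_{L_j}\lesssim\rho.
\end{equation}

\begin{Lemma}\label{lem:orth}
For sums over any set of critical indices, $\|\sum\gamma_j\|_2^2\lesssim\sum a_j^2r_j$.
\end{Lemma}

\begin{proof}
The last term in \eqref{eq:split} has integral zero, is supported in $J_j$, and is constant on each $J_i$ with $i<j$. So these terms are pairwise orthogonal. Their squared norms are $O(a_j^2r_j)$.

It remains to treat functions $f_j$ of integral zero adapted to $R_j$, where either $R_j=r_j$ for all $j$, or $R_j=|J_j|$ for all $j$. Let $R=2^{-l}$. Let $\Phi_l$ and $A_l$ be the sums of $f_j$ and of $a_j^2r_j$ over the indices with $R/2<R_j\le R$. For these indices the intervals $L_j$ are disjoint by \eqref{eq:double}, so
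\[
\sum_j\frac{r_j}R\Big(1+\frac{|t-u_j|}R\Big)^{-2}\lesssim1\qquad\text{for all }t.
\]
Let $\phi_j$ be either $f_j(\cdot+\sigma)-f_j$, or $R^{-1}$ times the primitive of $f_j$ which vanishes at $\pm\infty$. In both cases the last estimate gives $\sum|\phi_j|/a_j\lesssim1$. By the Cauchy--Schwarz inequality, $\|\sum\phi_j\|_2^2\lesssim\sum a_j\|\phi_j\|_1$. Therefore
\[
\|\Phi_l(\cdot+\sigma)-\Phi_l\|_2^2\lesssim(2^l|\sigma|)^{1/3}A_l,\qquad
\Big\|\int_{-\infty}^{\,\cdot}\Phi_l\Big\|_2^2\lesssim4^{-l}A_l .
\]
Take $\sigma=2^{-k}$. Plancherel's theorem gives
\[
\int_{2^k\le|\xi|<2^{k+1}}|\widehat\Phi_l(\xi)|^2d\xi\lesssim2^{-|k-l|/3}A_l.
\]
Hence $\|\sum_l\Phi_l\|_2^2\lesssim\sum_k\big(\sum_l2^{-|k-l|/6}A_l^{1/2}\big)^2\lesssim\sum_lA_l$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:carry}]
Extend the finitely many functions $s''/s'$ to uniformly continuous functions on $\R$. Their oscillation on each component of $\Omega_n$ is at most $\omega(\rho)$, where $\omega(\rho)\to0$ as $\rho\to0$. Subtracting from $N$ a constant on each such component does not change $\int N\gamma_j$. Sum \eqref{eq:cost2} separately for each generator, and apply the Cauchy--Schwarz inequality, Lemma \ref{lem:orth} and \eqref{eq:geom}. This gives
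\[
c_n-c_0\lesssim\omega(\rho)\Big(\sum a_j^2r_j\Big)^{1/2}+\rho c_n
\lesssim\omega(\rho)\Big(c_n\sum m_j+c_n^2\Big)^{1/2}+\rho c_n.
\]
The sets $J_j\setminus\Omega_{j-1}$ are disjoint, so $\sum m_j\le|\Omega_n|\lesssim1$. Thus $c_n-c_0\lesssim\omega(\rho)+\rho$. If $\mc B=\{B\}$, then $\sum m_j\le|B\cap\Omega_n|\lesssim c_n$ by \eqref{eq:mean}, and so $c_n-c_0\lesssim(\omega(\rho)+\rho)c_n$. Both assertions follow for small $\rho$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}

We apply Proposition \ref{prop:carry} twice, with $\theta=1/8$ and $z'=\min C$. The orbit of $z'$ enters every open interval which meets $C$. In both applications some member of $\mc B$ contains $(-\infty,z')$, so $\eta(J')=1$ whenever $z'\in J'$.

The first application is auxiliary. It shows that finitely many gaps cover all of $\R$ except a set of measure less than $\rho/2$; for analytic circle groups this follows from \cite{DKN}. Let $\mc B$ consist of $B=\R\setminus C$. Since $C$ is compact and nowhere dense, \eqref{eq:mean} gives a positive lower bound for $\eta$ on intervals of length at least $\rho$. By Proposition \ref{prop:carry}, $\eta$ has a positive lower bound on all intervals which meet $C$.

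Suppose that $|C|>0$, and let $0<\delta<1$. By the Lebesgue density theorem there are $t_0>0$ and a set of positive measure of points $p$ such that $|B\cap(p-t,p+t)|\le\delta t$ for all $t\le t_0$. Take two such points $x<y$ with $y-x<t_0$. Then $J=(x,y)$ meets $C$, and \eqref{eq:kernel} gives $\eta(J)\lesssim\delta$. For small $\delta$ this is a contradiction.

So we can choose $k$ gaps, including the unbounded ones, whose union has a complement of measure less than $\rho/2$. We use them to define marked gaps. For the second application, let $\mc B$ be the invariant family of all unions of at most $k$ marked gaps. By \eqref{eq:mean}, $\eta(J')\ge1/2$ if $|J'|\ge\rho$. So Proposition \ref{prop:carry} gives $\eta(J)>1/4$ for every $J$ which meets $C$.

A single marked gap $G$ then contributes more than $1/(4k)$ to one of the averages defining $\eta(J)$. Write $G\cap J=(p,q)$, $\ell=q-p$ and $d=\dist(G\cap J,\partial J)$. If $d>0$, then
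\[
\frac1{4k}<1-\frac{W_J(p)}{W_J(q)}\le1-\Big(\frac d{d+\ell}\Big)^{14}\le\frac{14\,\ell}d .
\]
So the proposition holds with $K_0=56k$. \qed

\section{Schreier graphs for exceptional minimal sets}\label{sec:graphs}

From Section \ref{sec:gaps} we use only Proposition \ref{prop:gap}, which is symmetric in left and right. We state results for right germs.

\subsection{One-sided holonomy}

Put $\tau=1/(2K_0+2)$.

\begin{Lemma}\label{lem:rigid}
Suppose that a word $g$ fixes $p$ and $q$, and $|g'-1|\le\tau$ on $[p,q]$. Then $g$ fixes $C\cap[p,q]$ pointwise.
\end{Lemma}

\begin{proof}
Otherwise some component $J\subset[p,q]$ of $\{g\ne\mathrm{id}\}$ meets $C$. Let $G$ be given by Proposition \ref{prop:gap}. The interval $G\cap J$ is a component of $J\setminus C$ with an endpoint in $J$, so $g$ moves it off itself. But its midpoint is within $(K_0+\frac12)|G\cap J|$ of a fixed point, and so moves by less than $|G\cap J|/2$.
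\end{proof}

\begin{Lemma}\label{lem:cyclic}
The group $\mc H^+(x)$ is either trivial, or infinite cyclic and generated by a contraction, that is, a word $f$ with $x<f(t)<t$ for all $t>x$ near $x$.
\end{Lemma}

\begin{proof}
If fixed points of a word $g$ accumulate on $x$ from the right, then $g'(x)=1$, and the right germ of $g$ is trivial by Lemma \ref{lem:rigid}. So every non-trivial element is a contraction or the inverse of one. The contractions therefore form the positive cone of a bi-invariant total order.

Fix a contraction $f$, and a gap $G=(p,q)$ in its basin to the right of $x$. Let $g$ be a contraction with $g^k\ge f$ on $C$ just to the right of $x$. Then $g'(x)^i\ge f'(x)$ for $0\le i\le k$. For large $n$, the $k+1$ distinct gaps $g^if^n(G)$ lie in $f^n([f(p),q])$ and have length at least $f'(x)|f^n(G)|/2$. The iterates of $[f(p),q]$ have summable lengths, so $f^n$ has uniformly bounded distortion on this interval. Hence $k$ is bounded in terms of $f$ and $G$ alone.

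Thus the order is Archimedean, and by H\"older's theorem the ordered group embeds in $\R$. The image is discrete, because the bound on $k$ does not depend on $g$.
\end{proof}

\subsection{Cones}

Let $\mc G_\eps$ be the graph spanned by the marked gaps of length less than $\eps$. We always take $\eps$ smaller than $\rho_0$ and than the lengths of the gaps which define the marking. A vertex of $\mc G_\eps$ adjacent to a gap of length at least $\eps$ is a \emph{rim gap}. Rim gaps have length at least $\eps/\beta$, so there are finitely many. Every component of $\mc G_\eps$ contains one.

\begin{Lemma}\label{lem:transport}
For each $K\ge1$ there is $\eps=\eps(K)<\rho_0/(5K)$ with the following property. If $G,G'$ lie in one component of $\mc G_\eps$, there is a word $\varphi_{G,G'}$ which is defined on $KG$, maps $G$ to $G'$, and has derivative on $KG$ within a factor $2$ of $|G'|/|G|$. The word of every path in $\mc G_\eps$ from $G$ to $G'$ is defined and equal to $\varphi_{G,G'}$ on $C\cap KG$.
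\end{Lemma}

\begin{proof}
We first recall the Schwartz--Sacksteder estimate. Let $G=G_0,\dots,G_n$ be a path in which $G_0,\dots,G_{n-1}$ are distinct and shorter than $\eps$. Their total length is at most the total length $\sigma(\eps)$ of all gaps shorter than $\eps$, which tends to $0$ with $\eps$. For small $\eps$, the word of the path is defined on $(2K+1)G$, and its derivative there is within a factor $e^{O(K\sigma(\eps))}\le2$ of $|G_n|/|G|$. Indeed, by induction the earlier images of $(2K+1)G$ have total length $O(K\sigma(\eps))<\rho_0$, and the functions $\log s'$ are Lipschitz.

Fix $\eps_1$ for which this holds. Each $G\in\mc G_{\eps_1}$ is joined by such a path to a gap of length between $\eps_1$ and $\beta\eps_1$. Every interval of length $\eps_1/2$ contains an interval of definite length disjoint from $C$. Pulling back, we find $\delta>0$, independent of $G$, such that both components of $(2K+1)G\setminus2KG$ contain an interval of length $\delta|G|$ disjoint from $C$.

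Now let $g$ be the word of a simple loop in $\mc G_\eps$ based at $G$. It fixes the endpoints of $G$. If $\eps<\eps_1$ is small enough, then on $(2K+1)G$ we have $|g'-1|\le\tau$, and $g$ moves points by less than $\delta|G|/2$. So the midpoint of each of the two intervals just found stays in its own gap. Consequently $g$ fixes the endpoint of that gap nearer to $G$. By Lemma \ref{lem:rigid}, $g$ fixes $C\cap2KG$ pointwise.

A simple path from $G$ to $G'$ maps $KG$ into $2KG'$. By induction on length, every path from $G$ in $\mc G_\eps$ therefore acts on $C\cap KG$ in the same way as its loop erasure. In particular closed paths act trivially, so any two paths from $G$ to $G'$ act in the same way. Take for $\varphi_{G,G'}$ the word of a simple path.
\end{proof}

Consider a germ graph, or a Schreier graph on which heights are defined. Let $v$ be a vertex with $\bar v\in KG$, where $G$ lies in a component $\mc C$ of $\mc G_{\eps(K)}$. By Lemma \ref{lem:transport},
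\[
\pi(G')=\varphi_{G,G'}\,v
\]
defines a label-preserving map of $\mc C$ into the graph. Its image $A=A(v,G)$ is a \emph{cone}, and the image $\partial A$ of the rim gaps is its \emph{rim}. Cones have the following properties.
\begin{enumerate}
\item[(C1)] $A$ is connected, and every edge leaving $A$ starts in $\partial A$. This is because the same generators are defined on $G'$ and at the position of $\pi(G')$, which lies in $2KG'$.
\item[(C2)] $\partial A$ has diameter at most a constant $D=D(K)\ge3$, since there are finitely many rim gaps.
\item[(C3)] $\hgt(\pi(G'))/\hgt(v)$ is within a factor $2$ of $|G'|/|G|$. In particular, no height in $A$ exceeds $4\beta$ times the height of any rim vertex.
\end{enumerate}
Choose $\eps'(K)<\eps(K)$ so small that, when $|G|<\eps'(K)$, all heights on the rim exceed $\beta^D\hgt(v)\ge4\beta\hgt(v)$. We then call the cone \emph{deep}. In a deep cone, $v$ is at distance more than $D$ from the rim.

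Put $K_1=K_0+1$. Let $Z$ be the set of points of $C$ which lie in no $K_1G$ with $G$ marked and $|G|<\eps'(K_1)$.

\begin{Lemma}\label{lem:Z}
The set $Z$ is finite.
\end{Lemma}

\begin{proof}
Otherwise it contains points $x<z<y$ with $y-x<\eps'(K_1)$. Proposition \ref{prop:gap} gives a marked gap $G\subset(x,y)$ such that $K_1G$ contains $x$ or $y$.
\end{proof}

\subsection{Non-conical points}

A point $p\in C$ is \emph{conical} if, for some $K$, it lies in $KG$ for arbitrarily short marked gaps $G$. This property depends only on the orbit of $p$. By minimality, marked gaps accumulate at every point of $C$. So a point fixed by a word with derivative different from $1$ is conical. Hence heights are defined on $\Lambda(p)$ whenever $p$ is not conical.

\begin{Lemma}\label{lem:cusp}
Let $p\in C$ be non-conical. There are an open interval $V\ni p$ and words $\psi_q$, $q\in\Lambda(p)$, defined on $V$, with $\psi_q(p)=q$ and $\psi_p=\mathrm{id}$, such that:
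\begin{enumerate}
\item the $\psi_q$ have uniformly bounded distortion on $V$, $|\psi_q(V)|<\rho_0$, and $\psi_q'(p)\to0$ as $q$ leaves finite sets;
\item $s\psi_q=\psi_{s(q)}$ on $C\cap V$ for all but finitely many edges $(q,s)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use cones in $\Lambda(p)$ with $K=K_1$. Let $q=q_0\notin Z$. As long as $q_{i-1}\notin Z$, choose a deep cone $A_i=A(q_{i-1},G_i)$ and a vertex $q_i\in\partial A_i$. By (C3), the rim of $A_{i+1}$ is higher than all of $A_i$. By (C1), $A_i\subset A_{i+1}$.

Suppose that the process never stops. Then $\hgt(q_i)\to\infty$. Since $q\in A_i$, we have $q\in2K_1G'$ for a marked gap with $|G'|\le4\eps(K_1)\hgt(q)/\hgt(q_i)$. So $q$ is conical, a contradiction. Thus $q$ lies in a cone whose rim meets $Z$. There are finitely many such cones, since the map $\pi$ is determined by its value on one rim gap.

Remove from $\Lambda(p)$ the rims of these cones, the points of $Z$, and $p$. Finitely many components remain, and each of them, say $\mc D$, lies in a single cone $A(v,G)$. Over $\mc D$ the map $\pi$ is a covering, and its fibres are finite by (C3). The word of a loop in $\mc D$ is increasing, so it permutes the gaps of a fibre trivially. Hence $\pi$ has a section $q\mapsto G_q$ over $\mc D$.

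Fix $o\in\mc D$ and a word $\psi_o$ taking $p$ to $o$. For the other $q\in\mc D$ put
\[
\psi_q=\varphi_{G,G_q}\,\varphi_{G,G_o}^{-1}\,\psi_o .
\]
For the finitely many removed vertices $q\ne p$, choose any word taking $p$ to $q$. For small $V$, Lemma \ref{lem:transport} gives (1), and gives (2) for all edges inside the components $\mc D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hol}]
The relative holonomy group at $x$ embeds in the product of the one-sided groups, which are cyclic and torsion-free by Lemma \ref{lem:cyclic}. If it is non-trivial, then $x$ is an endpoint of a component of $\{g\ne\mathrm{id}\}$ for some word $g$. There are countably many such points.

Now let $p$ be, say, the right endpoint of a gap. It remains to show that $\mc H^+(p)$ is non-trivial. Suppose that it is trivial, so that heights are defined on $\Lambda(p)$.

We claim that $p$ is not conical. Let $p\in KG$ with $G$ marked and very short, and put $\eps=\eps(K+1)$. The interval $(p-|G|,p)$ misses $C$ and lies in $(K+1)G$. Transporting $G$ to a rim gap by Lemma \ref{lem:transport}, we send $p$ to an endpoint of a gap of length at least $\eps/(2\beta)$, with derivative at least $\eps/(2\beta|G|)$. There are finitely many such endpoints, and each has a fixed height. So $|G|$ is bounded below, as claimed.

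Apply Lemma \ref{lem:cusp}. Since $\mc H^+(p)$ is trivial, we can shrink $V$ so that (2) holds for all edges. Then every word defined at a point of $C\cap V$ agrees on $C\cap V$ with some $\psi_q$. As $C$ is perfect, derivatives of words at points of $C\cap V$ are bounded. This is absurd, since the orbit of Sacksteder's hyperbolic fixed point meets $V$.
\end{proof}

\subsection{The bottleneck property}

We use the following observation.
\begin{itemize}
\item[($*$)] Let $A$ be a set of vertices, and suppose that all edges leaving $A$ start in a set $\partial A$ of diameter at most $D$. Let a geodesic contain a vertex in $A$ and a vertex outside $A$, both at distance more than $D$ from $\partial A$. Then $\partial A$ meets the geodesic between these vertices, and meets every path with the same endpoints as the geodesic.
\end{itemize}
Indeed, the geodesic meets $\partial A$ between the two vertices, and so cannot return to $\partial A$ beyond either of them. Exactly one of its endpoints therefore lies in $A$.

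\begin{Prop}\label{prop:bottle}
Every germ graph has the bottleneck property.
\end{Prop}

\begin{proof}
Suppose not. Then there are geodesics $\gamma_k$ and vertices $w_k=\gamma_k(0)$ such that some path joining the endpoints of $\gamma_k$ stays at distance more than $k$ from $w_k$. In particular, $\gamma_k(i)$ is defined for $|i|\le k$. To reach a contradiction it suffices to apply ($*$), for infinitely many $k$, to $\gamma_k(i)$ and $\gamma_k(j)$ with $i$, $j$ and $D$ independent of $k$.

Pass to a subsequence along which, for each $i$, the label of the $i$-th edge stabilises and the position of $\gamma_k(i)$ converges to some $p_i\in C$. Then $(p_i)_{i\in\Z}$ is a path in a Schreier graph.

\emph{Step 1: we may assume that all $p_i$ lie in $Z$ and are non-conical.} Let $G$ be marked with $|G|<\eps'(K)$. We claim that only finitely many indices $i$ have $p_i\in KG$.

By (C3), the vertices of a cone $A(v,G)$ which are at least as high as $v$ come from gaps of length at least $|G|/2$. They therefore lie within some distance $\ell=\ell(K,G)$ of $v$, and they include the rim. Suppose that $p_i,p_j\in KG$ and $|i-j|>\ell+D(K)$. For large $k$, the vertices $\gamma_k(i)$ and $\gamma_k(j)$ have positions in $KG$. Call them $v$ and $v'$, with $\hgt(v)\le\hgt(v')$. Then $v'\notin A(v,G)$, and both vertices are at distance more than $D(K)$ from the rim. Now ($*$) gives a contradiction, proving the claim.

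So every subsequential limit of $(p_i)_{i\ge0}$ lies in $Z$ and is non-conical. Replace $w_k$ by $\gamma_k(i_k)$, where $i_k\to\infty$ sufficiently slowly, and pass to a subsequence again. All points of the new limit path are subsequential limits of the old one. This completes Step 1.

\emph{Step 2: coordinates near $w_k$.} Put $p=p_0$. Passing to a subsequence and using symmetry, we may assume that either $\bar w_k>p$ for all $k$, or $\bar w_k=p$ for all $k$ and our graph consists of right germs. In both cases $C$ accumulates on $p$ from the right. Let $f$ be the generator of $\mc H^+(p)$ given by Lemma \ref{lem:cyclic}, with $f=\mathrm{id}$ if the group is trivial. Since $p$ is non-conical, $f'(p)=1$.

Take the words $\psi_q$ of Lemma \ref{lem:cusp}. On a small interval $V^+=[p,p+\delta)$ we have, for every edge $(q,s)$,
\[
s\psi_q=\psi_{s(q)}f^{\,n(q,s)}\quad\text{on }C\cap V^+,
\]
where the integers $n(q,s)$ vanish with finitely many exceptions. Let $n_*$ bound their absolute values. Whenever $f^n(\bar w_k)\in V^+$, write
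\[
[q,n]=\psi_qf^nw_k.
\]
For large $k$ this vertex is defined for all $n\ge0$, and for any prescribed finite set of negative $n$. The generators defined at its position are those defined at $q$, and $s[q,n]=[s(q),n+n(q,s)]$.

Consequently there are integers $n_i$, with $|n_{i+1}-n_i|\le n_*$, such that $\gamma_k(i)=[p_i,n_i]$ for each $i$ and all large $k$. The $p_i$ range over a finite set, by Lemma \ref{lem:Z}. So $[p_i,n_i]$ is at uniformly bounded distance from $[p,n_i]$, and
\[
|i-j|\le\mathrm{const}\cdot(1+|n_i-n_j|).
\]
Since $\gamma_k$ is injective, $f$ is non-trivial. The inequality shows that $n_i$ tends to $+\infty$ in one direction and to $-\infty$ in the other.

Let $A_k=\{[q,n]:q\in\Lambda(p),\ n\ge0\}$. An edge leaving $A_k$ starts at a vertex $[q,n]$ with $0\le n<n_*$ and $n(q,s)\ne0$. These vertices lie within a distance of $w_k$ which is bounded independently of $k$.

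\emph{Step 3: for fixed $m\ge1$ and large $k$, we have $[p,-m]\notin A_k$.} Suppose that $[p,-m]=[q,n]$ for infinitely many $k$, where $q$ and $n\ge0$ depend on $k$. Put $u=f^n(\bar w_k)$ and $t=f^{-m}(\bar w_k)$. Both tend to $p$. Comparing positions and heights, we get
\begin{equation}\label{eq:germ}
\psi_q(u)=t,\qquad\psi_q'(u)\,(f^{m+n})'(t)=1.
\end{equation}
If $q=p$, then $f^{m+n}$ fixes $t$. So $t=p$ and the right germ of $f^{m+n}$ is trivial, which is false. Thus $q\ne p$, and hence $u,t>p$. The derivatives of the $\psi_q$ are bounded, so $q\to p$. By Lemma \ref{lem:cusp}, $\lambda=\psi_q'(p)\to0$.

Put $d=\mathrm{id}-f$, and fix a gap $H\subset V^+$. For large $k$, the gap $\psi_q(H)$ lies to the right of $t$, at distance $O(\lambda)$, and has length comparable to $\lambda$. Since $f$ moves this gap off itself, $d\ge|\psi_q(H)|$ at its right endpoint. As $d'(p)=0$, it follows that $d(t)\ge\mathrm{const}\cdot\lambda$.

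The iterates of $[f(t),t]$ have disjoint interiors, so $f^{m+n}$ maps this interval onto $[f(u),u]$ with bounded distortion. Therefore
\[
(f^{m+n})'(t)=O\big(d(u)/d(t)\big)=o(1/\lambda).
\]
Since $\psi_q'(u)=O(\lambda)$, this contradicts \eqref{eq:germ}.

\emph{Conclusion.} Fix $i$ and $j$ with $n_i$ and $-n_j$ very large. For large $k$, both $\gamma_k(i)$ and $\gamma_k(j)$ are far from all edges leaving $A_k$. The first lies in $A_k$. The second is at bounded distance from $[p,n_j]$, and so lies outside $A_k$ by Step 3. Now ($*$) gives the required contradiction.
\end{proof}

\subsection{Ends and topology of the leaves}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Let $x\in C$ be accumulated from the right, say. By Proposition \ref{prop:bottle} and Lemma \ref{lem:bottle}, $\Lambda^+(x)$ is quasi-isometric to a tree $T$ of bounded valence. We show that $T$ is bushy.

Let $f$ fix $z\in C$ with $f'(z)<1$, and let $U$ be a small interval about $z$. By minimality there is a word $g$ with $g(z)\in U\setminus\{z\}$. For large $l$, the words $f_1=f^l$ and $f_2=gf^l$ map $U$ onto disjoint subintervals of $U$, with derivatives at most $1/2$. By minimality and compactness, every vertex of $\Lambda^+(x)$ is within bounded distance of a vertex $v$ with $\bar v\in U$.

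For any sequence $(i_n)$ in $\{1,2\}$, the vertices $f_{i_n}\cdots f_{i_1}v$ form a quasi-geodesic ray with uniform constants, because the height is at least halved at each step. For fixed $n$, these $2^n$ vertices have distinct positions. Quasi-geodesic rays in $T$ stay uniformly close to geodesic rays. So the union of the geodesic rays from the image of $v$ has at least $\mathrm{const}\cdot2^n$ vertices within distance $O(n)$. For a large $n$ independent of $v$, this is more than two rays can contain. Hence $T$ is bushy, and $\Lambda^+(x)$ is quasi-isometric to $T_3$.

If $\mc H^+(x)$ is trivial, then $\Lambda(x)=\Lambda^+(x)$ and we are done. Otherwise $\mc H^+(x)\cong\Z$. Let $Y\subset\Lambda^+(x)$ be the union of the translates of a path which joins a vertex to its image under the generator. The components $E$ in Lemma \ref{lem:bottle}(1) have finite non-empty frontiers. They therefore have trivial stabilisers, and project isomorphically into $\Lambda(x)$. The $2\Delta$-neighbourhood of $Y$ has finite image.

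So $\Lambda(x)$ is a finite connected graph with finitely many of the graphs $E$ attached along finite sets. Having finite frontier, each infinite $E$ corresponds, up to bounded distance, to a finite union of half-trees of $T_3$, and is itself quasi-isometric to $T_3$. At least one $E$ is infinite, since the orbit of $x$ is. Hence $\Lambda(x)$, and with it the leaf through $x$, is quasi-isometric to $T_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surf}]
The leaves are orientable and have a Cantor set of ends. By the classification of open surfaces \cite{Ri}, we only have to locate their genus.

Let $L$ be the leaf through $x$, where $x$ is accumulated from the right, say. Let $L^+\to L$ be the covering with group $\mc H^+(x)$. Each loop in $L^+$ has holonomy which fixes $C\cap(x,x+\delta)$ for small $\delta$. Each non-trivial element of $\mc H^+(x)$ moves all these points, by Lemma \ref{lem:cyclic}. So, as in Reeb's stability theorem, a compact subsurface of $L^+$ lifts to an embedded copy in the leaf through each point of $C\cap(x,x+\delta)$, for some $\delta>0$.

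Suppose that some such covering contains a handle. By minimality, every sufficiently large ball in every leaf of $X$ contains a copy of it, and (1) holds.

Otherwise all these coverings are planar. Then leaves with trivial relative holonomy are planar, and by Theorem \ref{thm:hol} only countably many leaves remain. For such a leaf, take two loops in the kernel of $H_1(L)\to\mc H^+(x)$. Their intersection number is a sum of intersection numbers of closed lifts to $L^+$, and so is zero. A subgroup of corank at most one in $H_1(L)$ can be isotropic only if $L$ has genus at most $1$. This gives (2).
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that the mixture of end structures found in the solenoids of \cite{CFL} cannot occur in an exceptional minimal set of class $C^2$. All leaves of all such transversely orientable sets lie in one quasi-isometry class. In particular, for these minimal sets the topologically typical and the measure-theoretically typical leaf have the same ends, whichever measure is used.

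We have treated only compact minimal sets, and the estimates of Section \ref{sec:gaps} use the continuity of second derivatives. This leaves two questions.

\begin{Q}
Does Theorem \ref{thm:tree} hold when the holonomy maps are $C^1$ with derivatives of bounded variation, as in Denjoy's theorem?
\end{Q}

\begin{Q}
For a $C^2$ foliation of codimension one with all leaves dense in $M$, does the topologically generic leaf have the same number of ends as almost every leaf with respect to a harmonic measure?
\end{Q}

\end{document}
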